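\documentclass[10pt,twoside]{article}
\usepackage{amssymb,latexsym,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Err}{\mathcal{R}}

\begin{document}
\title{On the Joseph-Lundgren curve for the H\'enon-Lane-Emden system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study positive solutions of the H\'enon-Lane-Emden system
\[
-\Delta u=|x|^av^p,\qquad -\Delta v=|x|^bu^q\qquad\text{in }\R^N,
\]
where $N\ge3$, $p,q\ge1$, $pq>1$ and $a,b>-2$. Let $\alpha,\beta$ be its scaling exponents. We prove that a stable solution exists if and only if
\[
\alpha+\beta<N-2\quad\text{and}\quad pq\,\alpha\beta(N-2-\alpha)(N-2-\beta)\le\Big(\frac{(N-2)^2-(\alpha-\beta)^2}{4}\Big)^2 .
\]
Off the critical Sobolev hyperbola, the same condition decides whether there is a solution that is stable outside a compact set. Nothing is assumed about symmetry, boundedness or behaviour at infinity. Both results are new already for $a=b=0$ and $N\ge 11$, where for general $(p,q)$ this threshold had been reached only for radial or asymptotically homogeneous solutions.
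\end{abstract}

\section{Introduction and main results}

The subject of this paper is the weighted system
\begin{equation}\label{main}
\left\{\begin{array}{lcl}
-\Delta u&=&|x|^av^p\quad\text{in }\R^N,\\
-\Delta v&=&|x|^bu^q\quad\text{in }\R^N,
\end{array}\right.
\end{equation}
where throughout $N\ge3$, $p,q\ge1$, $pq>1$ and $a,b>-2$. Solutions are taken in $C^2(\R^N\setminus\{0\})\cap C(\R^N)$. The scaling exponents
\[
\alpha:=\frac{(b+2)p+a+2}{pq-1},\qquad \beta:=\frac{(a+2)q+b+2}{pq-1}
\]
are positive and satisfy $p\beta=\alpha+a+2>\alpha$ and $q\alpha=\beta+b+2>\beta$. The {\it critical Sobolev hyperbola} $\frac{N+a}{p+1}+\frac{N+b}{q+1}=N-2$ is the set where $\alpha+\beta=N-2$. It is the threshold for radial solutions.

\medskip
\noindent{\bf Theorem A. (Bidaut-V\'eron-Giacomini \cite{bvg})}\quad{\it System (\ref{main}) has a positive radial solution if and only if $\alpha+\beta\le N-2$.}
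\medskip

The H\'enon-Lane-Emden conjecture asserts that there is no positive solution at all when $\alpha+\beta>N-2$. Souplet \cite{so} proved it for $a=b=0$ and $N=4$. For $N=3$, Fazly-Ghoussoub \cite{fg} and Phan \cite{phan} proved it for bounded solutions, and Li-Zhang \cite{lz} removed that restriction. A recent preprint of OpenAI \cite{oa}, which we do not use, gives a proof in all dimensions.

When $\alpha+\beta\le N-2$ solutions do exist, and the question is whether they can be stable. A positive solution is {\it stable in} an open set $\Omega\subset\R^N\setminus\{0\}$ if there are positive $\zeta,\eta\in C^2(\Omega)$ with
\begin{equation}\label{lin}
-\Delta\zeta\ge p|x|^av^{p-1}\eta,\qquad -\Delta\eta\ge q|x|^bu^{q-1}\zeta\qquad\text{in }\Omega .
\end{equation}
It is {\it stable} if one can take $\Omega=\R^N\setminus\{0\}$, and {\it stable outside a compact set} if one can take $\Omega=\{|x|>R\}$ for some $R$. Every solution that is pointwise stable in the sense of \cite{fg} is stable in this sense. The following result extends to weights a theorem of Cowan \cite{cowan}.

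\medskip
\noindent{\bf Theorem B. (Fazly-Ghoussoub \cite{fg})}\quad{\it Let $a,b\ge0$, $0\le a-b\le(N-2)(p-q)$ and $\theta=\frac{pq(q+1)}{p+1}$. If $N<2+2\alpha\big(\sqrt\theta+\sqrt{\theta-\sqrt\theta}\big)$, then (\ref{main}) has no positive pointwise stable solution.}
\medskip

The expected threshold comes from the singular solution, whose components are multiples of $|x|^{-\alpha}$ and $|x|^{-\beta}$. We say that $(p,q)$ is {\it on or above the Joseph-Lundgren curve} if
\begin{equation}\label{JL}
\alpha+\beta<N-2\quad\text{and}\quad pq\,\alpha\beta(N-2-\alpha)(N-2-\beta)\le\Big(\frac{(N-2)^2-(\alpha-\beta)^2}{4}\Big)^2 .
\end{equation}

\noindent{\bf Theorem C. (Chen-Dupaigne-Ghergu \cite{cdg})}\quad{\it For $a=b=0$, there is a positive radial stable solution if and only if (\ref{JL}) holds. This requires $N\ge11$.}
\medskip

For non-radial solutions, the optimal result was obtained for the Lane-Emden equation by Farina \cite{fa}, for the H\'enon equation by Dancer-Du-Guo \cite{ddg}, and for the biharmonic equation by D\'avila-Dupaigne-Wang-Wei \cite{ddww}. The last proof rests on a monotonicity formula, and no such formula is known for general $(p,q)$. After the work of Hajlaoui-Harrabi-Mtiri \cite{hhm} and Mtiri-Ye \cite{my}, the best result for the unweighted system is the following.

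\medskip
\noindent{\bf Theorem D. (Dupaigne-Ghergu-Hajlaoui \cite{dgh})}\quad{\it Let $a=b=0$. Let $(u,v)$ be a positive solution that is stable, or is stable outside a compact set with $\alpha+\beta\ne N-2$. Then $N\ge11$ and $N\ge2+2x_0$, where $x_0$ is the largest root of $x^4-pq\,\alpha\beta(2x-\alpha)(2x-\beta)$. If in addition $(u,v)$ is asymptotically homogeneous, then (\ref{JL}) holds.}
\medskip

The bound $2+2x_0$ is what (\ref{JL}) would give if the term $(\alpha-\beta)^2$ were deleted, so there is a gap when $p\neq q$. For the weighted system, Huang-Zou \cite{hz} treat solutions that are stable outside a compact set. Their supercritical results assume $0\le a-b\le(N-2)(p-q)$ and $u\in L^{N/\alpha}(\R^N)$.

\subsection{The optimal Liouville theorem for stable solutions}

Our main result closes this gap, in all dimensions and for all weights.

\begin{thm}\label{stable}
Let $N\ge3$, $p,q\ge1$, $pq>1$ and $a,b>-2$. Then (\ref{main}) has a positive stable solution if and only if (\ref{JL}) holds.
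\end{thm}

Compared with Theorem B, the condition on $a-b$ is gone and the bound on the dimension is the optimal one. Under (\ref{JL}), the stable solutions we exhibit are radial and satisfy (\ref{lin}) with equality.

\subsection{Solutions that are stable outside a compact set}

The next result is the counterpart, for the full system and up to the Joseph-Lundgren curve, of the finite Morse index theorems in \cite{fg}.

\begin{thm}\label{outside}
Let $N\ge3$, $p,q\ge1$, $pq>1$ and $a,b>-2$. If (\ref{main}) has a positive solution that is stable outside a compact set, then either $\alpha+\beta=N-2$ or (\ref{JL}) holds.
\end{thm}

The first alternative cannot be omitted, since for $a=b=0$ the critical ground states are stable outside a compact set; see \cite{dgh}. We do not treat sign-changing solutions, nor the range $\min\{p,q\}<1$.

The usual stability inequality for systems \cite{cowan,cg,dfs,fg} is proved by a Picone argument that discards the term $|\nabla\log(\eta/\zeta)|^2$. On the singular solution, this term is exactly the missing $(\alpha-\beta)^2$. We keep it, and we exploit it through test functions that depend on the unknown ratio $\eta/\zeta$. Two further ideas come from earlier work. Testing with a power of $u$ and with a matching power of $v$, and adding the results, goes back to \cite{hhy,hhm}. Dividing first by the singular solution is taken from \cite{dgh}.

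\section{The stability inequality and first integral estimates}

Put $n:=N-2$, $\lambda(s):=s(n-s)$ and
\[
d:=\beta-\alpha,\qquad \kappa:=\frac{n-\alpha-\beta}2,\qquad H:=\frac{n^2-d^2}4,\qquad G:=\sqrt{pq\,\lambda(\alpha)\lambda(\beta)},
\]
where $G$ is used only when $\kappa>0$. Thus (\ref{JL}) reads $\kappa>0$ and $G\le H$.

We write $x=e^t\theta$ and work on the cylinder $\R\times S^{N-1}$. Gradients and integrals refer to the product metric, unless they are written with $dx$ or $dS$. The operator $\mathcal L:=-|x|^2\Delta$ becomes $-\partial_t^2-n\partial_t-\Delta_\theta$. If $\Psi>0$ is $C^2$, $A\in\R$ and $W=\log\Psi+At$, an integration by parts gives
\begin{equation}\label{id}
\int m\,\frac{\mathcal L\Psi}{\Psi}=\int \Big(\nabla m\cdot\nabla W-m|\nabla W|^2-(n-2A)\,mW_t+\lambda(A)\,m\Big)
\end{equation}
for every compactly supported Lipschitz function $m$.

In Sections 2--4, $(u,v)$ is a positive solution that is stable in $\{t>t_0\}$, where $t_0\ge-\infty$. Define
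\[
f=e^U:=|x|^\alpha u,\qquad g=e^V:=|x|^\beta v,\qquad \sigma:=\log(\eta/\zeta)+d\,t,
\]
\[
P:=\frac{g^p}f,\qquad Q:=\frac{f^q}g,\qquad X:=pg^{p-1}e^{\sigma},\qquad Y:=qf^{q-1}e^{-\sigma}.
\]
Then
\[
\mathcal Lu=Pu,\qquad \mathcal Lv=Qv,\qquad \mathcal L\zeta\ge X\zeta,\qquad \mathcal L\eta\ge Y\eta,\qquad XY=pq\,PQ .
\]
Exchanging $(u,\zeta,p,a)$ with $(v,\eta,q,b)$ changes the signs of $d$ and $\sigma$ and preserves this setting. A {\it cut-off} is a Lipschitz function $\psi(t)$ with compact support in $(t_0,\infty)$. We set $K_T:=\{|t-T|<1\}$ and $K_T':=\{|t-T|<2\}$. Positive constants $c,C$ may depend on the solution, but not on $\psi$ or $T$.

\begin{lemma}\label{stab}
For every Lipschitz function $\phi$ with compact support in $\{t>t_0\}$,
\begin{equation}\label{S}
\int(X+Y)\phi^2\le\int 2|\nabla\phi|^2+\int\Big(2H+d\,\sigma_t-\frac12|\nabla\sigma|^2\Big)\phi^2 .
\end{equation}
In particular,
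\begin{equation}\label{S0}
\int\sqrt{pq\,PQ}\;\phi^2\le\frac12\int(X+Y)\phi^2\le\int|\nabla\phi|^2+\frac{n^2}4\int\phi^2 .
\end{equation}
Moreover, with $\Sigma:=1+P+Q+X+Y$, there is $s>0$ such that
\begin{equation}\label{low}
f+g\le2\Sigma^s,\qquad \int_{K'_T}\big(\Sigma+|\nabla U|^2+|\nabla V|^2\big)\le C\quad\text{for }T>t_0+3 .
\end{equation}
\end{lemma}

\noindent{\bf Proof:} Use (\ref{id}) with $m=\phi^2$ for $W_1=\log\zeta+\frac{n-d}2t$ and for $W_2=\log\eta+\frac{n+d}2t$. In both cases $\lambda(A)=H$, and $W_2-W_1=\sigma$. Adding the two identities,
\[
\int(X+Y)\phi^2\le\int 2\phi\nabla\phi\cdot\nabla(W_1+W_2)+\int\Big(2H+d\,\sigma_t-\frac12|\nabla(W_1+W_2)|^2-\frac12|\nabla\sigma|^2\Big)\phi^2 .
\]
Young's inequality gives (\ref{S}). Then (\ref{S0}) follows from $d\,\sigma_t-\frac12|\nabla\sigma|^2\le\frac12d^2$.

The pointwise bound in (\ref{low}) follows from $f^{pq-1}=PQ^p$ and $g^{pq-1}=P^qQ$. The integral of $X+Y$ is bounded by (\ref{S0}). Finally, (\ref{id}) with $m=\psi^2$ and $W=U$ gives $\int(P+\frac12|\nabla U|^2)\psi^2\le C\int(\psi^2+\psi'^2)$, and likewise for $Q$ and $V$. This last estimate does not use stability. \hfill$\Box$

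\begin{lemma}\label{rev}
Let $w>0$ be a $C^1$ function such that $\int|\nabla w|^2\psi^2\le C\int w^2(\psi^2+\psi'^2)$ for all cut-offs. Then, for $0<\delta<2$ and $T>t_0+2$,
\[
\int_{K_T}w^2\le C_\delta\Big(\int_{K_T'}w^\delta\Big)^{2/\delta}.
\]
\end{lemma}

\noindent{\bf Proof:} Let $2^*=\frac{2N}{N-2}$, and define $\vartheta\in(0,1)$ by $\frac12=\frac\vartheta{2^*}+\frac{1-\vartheta}\delta$. Put $l=\frac1{1-\vartheta}$ and $\xi=(1-|t-T|/2)_+$. The hypothesis with $\psi=\xi^l$ and Sobolev's inequality give $\|w\xi^l\|_{2^*}\le C\|w\xi^{l-1}\|_2$. Since $l\vartheta=l-1$, H\"older's inequality gives
\[
\|w\xi^{l-1}\|_2\le\|w\xi^l\|_{2^*}^\vartheta\Big(\int_{K_T'}w^\delta\Big)^{(1-\vartheta)/\delta}.
\]
The two estimates together prove the lemma. \hfill$\Box$
\medskip

Our aim is to find a function $w>0$ satisfying the stronger inequality
\begin{equation}\label{star}
\int\big(w^2+|\nabla w|^2\big)\psi^2\le C\int w^2\psi'^2\qquad\text{for all cut-offs }\psi .
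\end{equation}
The first lemma of this kind uses only (\ref{S0}). It is a weighted form of the argument in \cite{hhm,dgh}.

\begin{lemma}\label{sym}
Let $\varepsilon\ge0$ and $(A,B)=(\alpha,\beta)-\varepsilon(p+1,q+1)$. Put
\[
m_1=(|x|^Au)^{q+1},\qquad m_2=(|x|^Bv)^{p+1},\qquad w_\varepsilon^2=m_1+m_2 .
\]
Then, for all cut-offs,
\begin{equation}\label{loc}
\int\big(|\nabla\sqrt{m_1}|^2+|\nabla\sqrt{m_2}|^2\big)\psi^2\le C\int w_\varepsilon^2(\psi^2+\psi'^2).
\end{equation}
If $\lambda(A),\lambda(B)>0$ and
\begin{equation}\label{symcond}
\max\Big\{\frac{n^2}{4\lambda(A)},\frac{(q+1)^2}{4q}\Big\}\cdot\max\Big\{\frac{n^2}{4\lambda(B)},\frac{(p+1)^2}{4p}\Big\}<pq,
\end{equation}
then $w_\varepsilon$ satisfies (\ref{star}).
\end{lemma}

\noindent{\bf Proof:} Choose $h_1>\frac{(q+1)^2}{4q}$ and $h_2>\frac{(p+1)^2}{4p}$ with $h_1h_2=pq$. This is possible because $p,q\ge1$ and $pq>1$. Under (\ref{symcond}) we can also arrange that $h_1\lambda(A)>n^2/4$ and $h_2\lambda(B)>n^2/4$.

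Let $W=\log u+At$. Since $m_1W_t=\partial_tm_1/(q+1)$, identity (\ref{id}) with $m=m_1\psi^2$ gives
\begin{equation}\label{eqn}
\int m_1P\psi^2=\int m_1\big(q|\nabla W|^2+\lambda(A)\big)\psi^2+\Err .
\end{equation}
Here $\Err$ denotes any term bounded by $C\int m_1\big((1+|\nabla W|)|\psi\psi'|+\psi'^2\big)$. Subtract $h_1$ times (\ref{eqn}) from (\ref{S0}) with $\phi=\sqrt{m_1}\,\psi$. This gives
\[
\int m_1\big(\sqrt{pq\,PQ}-h_1P\big)\psi^2+\int m_1\Big[\Big(qh_1-\frac{(q+1)^2}4\Big)|\nabla W|^2+h_1\lambda(A)-\frac{n^2}4\Big]\psi^2\le\Err .
\]
Add to it $h_1/h_2$ times the corresponding inequality for $m_2$. The choice of $(A,B)$ gives $m_1P=m_2Q$, and therefore
\[
\Big(m_1+\frac{h_1}{h_2}m_2\Big)\sqrt{pq\,PQ}\ge2h_1m_1P=h_1m_1P+h_1m_2Q .
\]
So the terms involving $P$ and $Q$ can be dropped. Absorbing $\Err$ by Young's inequality proves both claims. \hfill$\Box$

\section{Estimates under the Joseph-Lundgren curve}

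In this section $\kappa>0$ and $G>H$. To use the full strength of (\ref{S}) we must deal with the term $d\,\sigma_t$. In the next lemma it is cancelled exactly, by the first order term in the equation of $f$ or of $g$. We write $c_1:=n-2\alpha$ and $c_2:=n-2\beta$.

\begin{lemma}\label{power}
Suppose $c_1c_2\ne0$. Let $h_1,h_2>1$ satisfy $h_1h_2=pq$, $h_1\lambda(\alpha)>H$ and $h_2\lambda(\beta)>H$. For $\rho\ge0$ put
\[
k_1=2+\rho(q-1),\qquad k_2=2+\rho(p-1),\qquad j_i=\frac{d\,k_i}{2h_ic_i}\quad(i=1,2),
\]
and assume that
\begin{equation}\label{ell}
\frac{k_i^2}{4(k_i-1)}\Big(1+\frac{h_i-1}{h_i}\,\frac{d^2}{c_i^2}\Big)<h_i,\qquad i=1,2 .
\end{equation}
Then $|j_1|,|j_2|<1$. If moreover $\rho=1+\frac12(j_2-j_1)$, then $w=(f^{k_1}e^{j_1\sigma}+g^{k_2}e^{j_2\sigma})^{1/2}$ satisfies (\ref{star}).
\end{lemma}

\noindent{\bf Proof:} Condition (\ref{ell}) is equivalent to
\begin{equation}\label{ell2}
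\frac{(k_i-2h_i)^2}{4h_i(h_i-1)}+j_i^2<1,
\end{equation}
which gives $|j_i|<1$.

Let $m_1=f^{k_1}e^{j_1\sigma}$. Take half of (\ref{S}) with $\phi=\sqrt{m_1}\,\psi$, and subtract $h_1$ times (\ref{id}) with $m=m_1\psi^2$ and $W=U$. We obtain
\[
\int m_1\Big(\frac{X+Y}2-h_1P\Big)\psi^2\le\int m_1\Big(\mathcal Q+\frac d2\sigma_t+h_1c_1U_t+H-h_1\lambda(\alpha)\Big)\psi^2+\Err,
\]
where $|\Err|\le C\int m_1\big((1+|\nabla U|+|\nabla\sigma|)|\psi\psi'|+\psi'^2\big)$ and
\[
\mathcal Q=\frac14\big|(k_1-2h_1)\nabla U+j_1\nabla\sigma\big|^2-h_1(h_1-1)|\nabla U|^2-\frac14|\nabla\sigma|^2 .
\]
By (\ref{ell2}) and Schwarz's inequality, $\mathcal Q\le-c(|\nabla U|^2+|\nabla\sigma|^2)$. By the choice of $j_1$,
\[
m_1\Big(\frac d2\sigma_t+h_1c_1U_t\Big)=\frac{h_1c_1}{k_1}\,\partial_tm_1,
\]
so after an integration by parts this term is of type $\Err$. Hence
\[
\int m_1\Big(\frac{X+Y}2-h_1P\Big)\psi^2+c\int\big(m_1+|\nabla\sqrt{m_1}|^2\big)\psi^2\le C\int m_1\psi'^2 .
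\]
By symmetry the same inequality holds with $m_2$ and $h_2Q$, where $m_2$ is any positive multiple of $g^{k_2}e^{j_2\sigma}$.

Define $\omega$ by $e^{2\omega}=X/Y=\frac pq\,g^{p-1}f^{1-q}e^{2\sigma}$. Since $j_2-j_1=2(\rho-1)$, we can normalize $m_2$ so that
\[
h_2m_2Q=h_1m_1P\,e^{2(\rho-1)\omega}.
\]
Now $\frac12(X+Y)=\sqrt{h_1h_2PQ}\,\cosh\omega$ and $|\rho-1|<1$. Therefore
\[
(m_1+m_2)\frac{X+Y}2\ge2\sqrt{h_1m_1P\cdot h_2m_2Q}\;\cosh\big((\rho-1)\omega\big)=h_1m_1P+h_2m_2Q .
\]
Adding the two integral inequalities gives (\ref{star}). \hfill$\Box$
\medskip

For very unequal weights, (\ref{ell}) may fail. In that case we replace the power of $\eta/\zeta$ by a bounded function of it.

\begin{lemma}\label{bounded}
If $\alpha,\beta\le n/7$, then $w_0=(f^{q+1}+g^{p+1})^{1/2}$ satisfies (\ref{star}).
\end{lemma}

\noindent{\bf Proof:} {\bf Step 1}: Choice of constants. We have $\lambda(\alpha),\lambda(\beta)\le\frac6{49}n^2$, $d^2\le\frac1{49}n^2$ and $G>H\ge\frac{12}{49}n^2$. Hence $pq>4$ and $d^2<G/12$.

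For $x\ge1$ put $M(x)=\max\{1,\frac{(x+1)^2}{2x^2}\}\in[1,2]$. We claim that $M(p)M(q)\le2$. Indeed $M=1$ on $[\frac52,\infty)$, and if $p,q<\frac52$, then $p,q>\frac85$ and $M(p),M(q)<\frac{169}{128}<\sqrt2$. Since $M(p)+M(q)\le1+M(p)M(q)\le3$, it follows that
\[
\Big(M(p)+\frac3{10}\Big)\Big(M(q)+\frac3{10}\Big)<3 .
\]
We can therefore choose $\theta_1,\theta_2>0$ with $\theta_1+\theta_2=1$ such that, for $\Lambda:=(3\theta_1\theta_2)^{-1/2}\ge2/\sqrt3$,
\begin{equation}\label{theta}
\theta_1\Lambda\Big(M(q)+\frac3{10}\Big)<\frac G{q\lambda(\alpha)},\qquad \theta_2\Lambda\Big(M(p)+\frac3{10}\Big)<\frac G{p\lambda(\beta)} .
\end{equation}
The reason is that the product of the right sides is $1$, the product of the left sides is a constant less than $1$, and the ratio $\theta_1/\theta_2$ is free.

\medskip
\noindent{\bf Step 2}: The test function. Let $m=g^{p+1}$, $r=X/G$ and $\Pi=XY/G^2$. Put
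\[
z=1+\frac{r-1}\Lambda,\qquad \chi=\frac rz,\qquad j=1-\frac\chi\Lambda,\qquad y=\frac{(r-1)^2}z,\qquad s=\frac{\Pi-1}z+\frac34y .
\]
Then $1-\frac1\Lambda<z\le\max\{1,r\}$ and $0<j<1$. Also $\chi+y=(r^2-r+1)/z\ge\frac34$, and
\[
\nabla\log\chi=j\nabla\log r=j\big(\nabla\sigma+(p-1)\nabla V\big).
\]
We apply (\ref{S}) with $\phi=\sqrt{m\chi}\,\psi$. Now $\Err$ denotes terms bounded by $C\int m\big((1+\sqrt y+|\nabla V|)|\psi\psi'|+\psi'^2\big)$. The terms of order zero are
\begin{equation}\label{t0}
\chi(X+Y-2H)=Gs+\frac G4y+2(G-H)\chi .
\end{equation}

For the gradient terms we use the inequality $|\xi+j\xi'|^2-|\xi'|^2\le|\xi|^2/(1-j^2)$ with $\xi'=\psi\nabla\sigma$. As $\chi/(1-j^2)=\Lambda/(1+j)$, it gives
\[
2|\nabla\phi|^2-\frac12\phi^2|\nabla\sigma|^2\le\frac{\Lambda m}{2(1+j)}\Big|\big(p+1+(p-1)j\big)\psi\nabla V+2\nabla\psi\Big|^2 .
\]
The function $j\mapsto\frac{(p+1+(p-1)j)^2}{2(1+j)}$ is convex, so on $[0,1]$ it is at most $p^2M(p)$. Thus
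\begin{equation}\label{t2}
\int\Big(2|\nabla\phi|^2-\frac12\phi^2|\nabla\sigma|^2\Big)\le\Lambda p^2M(p)\int m|\nabla V|^2\psi^2+\Err .
\end{equation}

For the first order term put $J=\Lambda\log z$, so that $J_t=\chi\,\partial_t\log r$. Then
\[
m\chi\sigma_t=\partial_t\Big[m\Big(J-\frac{p-1}{p+1}\Big)\Big]-mV_t\big[(p+1)J+(p-1)(\chi-1)\big].
\]
From $|\log z|\le|z-1|/\sqrt z$ we get $|J|\le\sqrt y$. We also have $(\chi-1)^2=(1-\frac1\Lambda)^2y/z\le y$. Hence
\begin{equation}\label{t1}
\int d\,\sigma_t\phi^2\le\int 2p|d|\,m\sqrt y\,|\nabla V|\psi^2+\Err\le\int m\Big(\frac3{10}\Lambda p^2|\nabla V|^2+\frac{10d^2}{3\Lambda}y\Big)\psi^2+\Err .
\end{equation}
Since $\frac{10d^2}{3\Lambda}<\frac{5\sqrt3}{36}G<\frac G4$, estimates (\ref{t0})--(\ref{t1}) yield
\[
\int m\big(Gs+c(1+y)\big)\psi^2\le\Lambda p^2\Big(M(p)+\frac3{10}\Big)\int m|\nabla V|^2\psi^2+\Err .
\]
As in (\ref{eqn}), we have $\int m(Q-\lambda(\beta))\psi^2=p\int m|\nabla V|^2\psi^2+\Err$. Multiply the last display by $\theta_2\lambda(\beta)/G$, subtract this identity, and use (\ref{theta}). After absorbing $\Err$ we find
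\begin{equation}\label{A}
\int g^{p+1}\big[\lambda(\beta)(1+\theta_2s)-Q\big]\psi^2+c\int g^{p+1}(1+|\nabla V|^2)\psi^2\le C\int g^{p+1}\psi'^2 .
\end{equation}
Let $s'$ be defined like $s$, with $Y/G$ in place of $r$. By symmetry,
\begin{equation}\label{B}
\int f^{q+1}\big[\lambda(\alpha)(1+\theta_1s')-P\big]\psi^2+c\int f^{q+1}(1+|\nabla U|^2)\psi^2\le C\int f^{q+1}\psi'^2 .
\end{equation}

\medskip
\noindent{\bf Step 3}: A pointwise inequality. By the definition of $s$,
\[
\Pi=1+s+\frac{s(r-1)}\Lambda-\frac34(r-1)^2\le1+s+\frac{s^2}{3\Lambda^2}=(1+\theta_1s)(1+\theta_2s).
\]
Regard $s$ as a continuous function of $(r,\Pi)\in(0,\infty)^2$. The two factors never vanish and equal $1$ at $(1,1)$, so they are always positive. The same is true for $s'$. Applying the inequality to the smaller of $s$ and $s'$, we get $(1+\theta_1s')(1+\theta_2s)\ge\Pi$. Since $\lambda(\alpha)\lambda(\beta)\Pi=PQ$, this implies
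\[
\lambda(\alpha)f^{q+1}(1+\theta_1s')+\lambda(\beta)g^{p+1}(1+\theta_2s)\ge2\sqrt{f^{q+1}g^{p+1}PQ}=f^{q+1}P+g^{p+1}Q .
\]
The sum of (\ref{A}) and (\ref{B}) now gives (\ref{star}). \hfill$\Box$
\medskip

We now check that Lemmas \ref{sym}, \ref{power} and \ref{bounded} together cover all parameters.

\begin{lemma}\label{key}
If $\kappa>0$ and $G>H$, there are $k_1,k_2\ge2$ and $j_1,j_2\in\R$ such that $w=(f^{k_1}e^{j_1\sigma}+g^{k_2}e^{j_2\sigma})^{1/2}$ satisfies (\ref{star}).
\end{lemma}

\noindent{\bf Proof:} By symmetry we may assume $\alpha\ge\beta$. Then $d\le0$, $c_2>0$, and
\begin{equation}\label{ord}
\lambda(\alpha)-\lambda(\beta)=|d|(n-\alpha-\beta)\ge0,\qquad p\lambda(\beta)>\alpha(n-\beta)\ge\lambda(\alpha).
\end{equation}
The function $k^2/(4(k-1))$ increases for $k\ge2$. Let $\Phi(x)=\frac{(3x+1)^2}{8(3x-1)}$ be its value at $k=2+\frac32(x-1)$. With $\ell:=\frac{21}{10}$ we have
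\begin{equation}\label{Phi}
\frac{(x+1)^2}{4x}\le\Phi(x)\le\frac x{\min\{\sqrt x,\ell\}}\qquad\text{for }x\ge1 .
\end{equation}
To see the second inequality, note that $(3y^2+1)^2-8y(3y^2-1)=(y-1)(9y^3-15y^2-9y-1)\le0$ for $1\le y\le\ell$, and that $\Phi(x)/x$ is decreasing.

If $\alpha\le n/7$, Lemma \ref{bounded} applies. Three cases remain.

\medskip
\noindent{\bf Case 1}: $n/7<\alpha\le6n/7$ and $G>n^2/4$. Put $x_1=\frac{n^2}{4\lambda(\alpha)}$ and $x_2=\frac{n^2}{4\lambda(\beta)}$. Then $x_1\le\frac{49}{24}<\ell$ and $x_1x_2<pq$, while $x_1\le x_2<px_1$ by (\ref{ord}). Hence
\[
x_1<\min\{\sqrt{pq},\ell\},\qquad x_2<p\min\{\sqrt q,\ell\}.
\]
By (\ref{Phi}), both $x_1\frac{(p+1)^2}{4p}$ and $x_2\frac{(q+1)^2}{4q}$ are less than $pq$. So (\ref{symcond}) holds with $\varepsilon=0$, and Lemma \ref{sym} applies.

\medskip
\noindent{\bf Case 2}: $n/7<\alpha\le6n/7$ and $G\le n^2/4$. By (\ref{ord}) and $n-\beta>\alpha$ we have $G^2>\alpha^3(n-\alpha)$. The right side is at least $n^4/16$ for $\alpha\in[n/2,6n/7]$. Thus $\alpha<n/2$ and $c_1>0$.

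Take $h_1=G/\lambda(\alpha)$ and $h_2=G/\lambda(\beta)$, and put $\delta=|d|/n<\frac12$. From $G\le n^2/4$ we get $(h_i-1)/h_i\le c_i^2/n^2$. So the bracket in (\ref{ell}) is at most $1+\delta^2$. Using (\ref{ord}) and $n-\alpha-\beta\ge|d|$, we find
\[
h_1^2=pq\frac{\lambda(\beta)}{\lambda(\alpha)}>q\,\frac{n-\beta}{n-\alpha}\ge\frac q{1-\delta}\ge q(1+\delta^2)^2,\qquad
h_2^2=pq\frac{\lambda(\alpha)}{\lambda(\beta)}\ge pq(1+4\delta^2)>p(1+\delta^2)^2 .
\]
The last inequality is strict because $\delta=0$ forces $q>1$. Furthermore,
\[
(1+\delta^2)h_1\le\frac{n^2+\alpha^2}{4\alpha(n-\alpha)}<\ell,
\]
since $47x^2-42x+5<0$ on $[\frac17,\frac12]$. Consequently $\sqrt q<\ell$ and $h_2=pq/h_1>(1+\delta^2)p/\ell$. Now (\ref{Phi}) gives $(1+\delta^2)\Phi(q)<h_1$ and $(1+\delta^2)\Phi(p)<h_2$.

Thus (\ref{ell}) holds for every $\rho\in[\frac12,\frac32]$, and for these $\rho$ we have $j_1,j_2\in(-1,0]$. The continuous map $\rho\mapsto1+\frac12(j_2-j_1)$ sends $[\frac12,\frac32]$ into itself. Lemma \ref{power} applies at a fixed point.

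\medskip
\noindent{\bf Case 3}: $\alpha>6n/7$. Then $\beta<n/7$ and $p>\alpha/\beta>6$. Also $c_1<0$ and $|c_1|<|d|<\min\{\frac65|c_1|,c_2\}$. Take $h_1=5q/3$ and $h_2=3p/5$. We have
\[
\lambda(\alpha)-H=\frac{d^2-c_1^2}4>0,\qquad h_2\lambda(\beta)>\frac35\alpha^2>\frac{n^2}4\ge H .
\]
Let $\rho\in[0,1]$, so that $k_1\le q+1$ and $k_2\le p+1<2h_2$. For $i=2$, the left side of (\ref{ell}) is less than $\frac{h_2^2}{2h_2-1}(2-\frac1{h_2})=h_2$. For $i=1$ we use $d^2/c_1^2<\frac32$. The left side is then at most $\frac{(q+1)^2}{4q}\cdot\frac{25q-9}{10q}$. This is less than $5q/3$, because $125q^3-123q^2-21q+27>0$ for $q\ge1$.

So (\ref{ell}) holds, with $j_1\in[0,1)$ and $j_2\in(-1,0]$. The map $\rho\mapsto1+\frac12(j_2-j_1)$ sends $[0,1]$ into itself, and Lemma \ref{power} applies at a fixed point. \hfill$\Box$

\section{On solutions that are stable outside a compact set}

This section contains the proof of Theorem \ref{outside}. We take $t_0$ finite and set $t_1=t_0+5$. A bar denotes the mean over $S^{N-1}$, and
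\[
F(t):=\bar f(t)^{q+1}+\bar g(t)^{p+1},\qquad \nu:=\frac1{p+1}+\frac1{q+1}<1 .
\]
Since $u$ and $v$ are continuous, they are superharmonic in all of $\R^N$. So $\bar u$ is non-increasing in $|x|$ and $|x|^n\bar u$ is non-decreasing, and the same holds for $\bar v$. It follows that $\log\bar f$, $\log\bar g$ and $\log F$ are Lipschitz functions on $\R$.

\begin{lemma}\label{energy}
The functions $F(T)$ and $\int_{K_T}w_0^2$ are bounded on $\R$. For $T\ge t_1$,
\begin{equation}\label{en}
cF(T)\le\int_{K_T}w_0^2\le CF(T),\qquad \|f\|_{H^1(K_T)}\|g\|_{H^1(K_T)}\le CF(T)^\nu .
\end{equation}
\end{lemma}

\noindent{\bf Proof:} By (\ref{loc}), Lemma \ref{rev} applies to $w_0$. Take $\delta$ small. Then (\ref{low}) gives $\int_{K_T}w_0^2\le C$, and Jensen's inequality gives $\int_{K_T}w_0^2\le CF(T)$, both for $T\ge t_1-1$. The lower bound in (\ref{en}) also follows from Jensen's inequality. On $\{t\le t_1\}$, $f$ and $g$ are bounded because $u$ and $v$ are continuous.

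Using (\ref{loc}) once more, $\int_{K_T}f^{q+1}(1+|\nabla U|^2)\le CF(T)$. By H\"older's inequality and (\ref{low}),
\[
\int_{K_T}f^2(1+|\nabla U|^2)\le\Big(\int_{K_T}f^{q+1}(1+|\nabla U|^2)\Big)^{\frac2{q+1}}\Big(\int_{K_T}(1+|\nabla U|^2)\Big)^{\frac{q-1}{q+1}}\le CF(T)^{\frac2{q+1}} .
\]
The estimate for $g$ is symmetric. \hfill$\Box$
\medskip

\noindent{\bf Proof of Theorem \ref{outside}:} Assume that $\kappa\ne0$ and that (\ref{JL}) fails. We reach a contradiction in four steps.

\medskip
\noindent{\bf Step 1}: The Pohozaev identity. For $\mu_1+\mu_2=n$ it reads (see \cite{fg,phan})
\begin{multline*}
\Big(\frac{N+a}{p+1}-\mu_1\Big)\int_{B_R}|x|^av^{p+1}dx+\Big(\frac{N+b}{q+1}-\mu_2\Big)\int_{B_R}|x|^bu^{q+1}dx\\
=\int_{|x|=R}\Big[R\Big(\frac{|x|^av^{p+1}}{p+1}+\frac{|x|^bu^{q+1}}{q+1}+2u_rv_r-\nabla_xu\cdot\nabla_xv\Big)+\mu_1u_rv+\mu_2uv_r\Big]dS .
\end{multline*}
The origin contributes nothing, since $|x||\nabla_xu|$ and $|x||\nabla_xv|$ are bounded near it by interior estimates. The two coefficients on the left add up to $-2\kappa(1-\nu)\ne0$, and we choose $\mu_1,\mu_2$ so that they are equal. On the cylinder the identity then gives, for every $\tau$,
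\[
\int_{t<\tau}e^{2\kappa t}w_0^2\le Ce^{2\kappa\tau}\int_{t=\tau}\Big(w_0^2+(f+|\nabla f|)(g+|\nabla g|)\Big).
\]
Averaging over $|\tau-T|<1$ and using Lemma \ref{energy}, we get
\begin{equation}\label{poh}
\int_{t<T-1}e^{2\kappa t}w_0^2\le Ce^{2\kappa T}F(T)^\nu\qquad\text{for }T\ge t_1 .
\end{equation}
If $\kappa<0$, letting $T\to\infty$ is already a contradiction; this way of concluding is that of \cite{my,hz}. From now on $\kappa>0$, and so $G>H$.

\medskip
\noindent{\bf Step 2}: We claim that $\liminf_{t\to\infty}F(t)>0$. The mean $\bar f$ is a bounded solution of $-\bar f''-c_1\bar f'+\lambda(\alpha)\bar f=\overline{g^p}$ on $\R$, and $0<\alpha<n$. Hence
\begin{equation}\label{rep}
\bar f(t)=\frac1n\int_\R\min\big\{e^{\alpha(t-s)},e^{-(n-\alpha)(t-s)}\big\}\,\overline{g^p}(s)\,ds,
\end{equation}
and there is a symmetric formula for $\bar g$. Since $n-\alpha$ and $n-\beta$ both exceed $2\kappa$, we can fix $\gamma,\gamma'$ with
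\[
\frac{2\kappa}\nu<\gamma<\min\{(q+1)(n-\alpha),(p+1)(n-\beta)\},\qquad 0<\gamma'<\min\{(q+1)\alpha,(p+1)\beta\}.
\]

Suppose the claim is false, and let $\varepsilon>0$ be small. Then there are intervals $I_i=[T_i,T_i+L_i]\subset[t_1,\infty)$ such that
\[
L_i\to\infty,\qquad F\le\varepsilon\ \text{ on }I_i,\qquad \inf_iF(T_i)>0 .
\]
Indeed, if $F\le\varepsilon$ near $+\infty$, we keep $T_i$ fixed. Otherwise we choose $s_i\to\infty$ with $F(s_i)\to0$, and we let $T_i$ be the last time before $s_i$ at which $F=\varepsilon$. Then $L_i=s_i-T_i\to\infty$, because $\log F$ is Lipschitz.

Put $\Omega_i(t)=e^{-\gamma(t-T_i)}+e^{-\gamma'(T_i+L_i-t)}$ and $D_i=\sup_\R F/\Omega_i<\infty$. For $T\notin I_i$ we have $\Omega_i(T)\ge1$ and $\int_{K_T}g^p\le C$. For $T\in I_i$, (\ref{en}) gives $\int_{K_T}g^p\le CF(T)^{\frac p{p+1}}\le C\varepsilon^{1-\nu}F(T)^{\frac1{q+1}}$. Hence, for all $T$,
\[
\int_{K_T}g^p\le C\Big(1+\varepsilon^{1-\nu}D_i^{\frac1{q+1}}\Big)\Omega_i(T)^{\frac1{q+1}} .
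\]
The function $\Omega_i^{1/(q+1)}$ is comparable to a sum of two exponentials whose rates lie in $(\alpha-n,\alpha)$. So, by (\ref{rep}), $\bar f(T)$ satisfies the same bound. Arguing symmetrically for $\bar g$, we obtain
\[
D_i\le C+C\varepsilon^{1-\nu}D_i,
\]
with $C$ independent of $\varepsilon$ and $i$. For $\varepsilon$ small this gives $D_i\le C$.

Now fix $L\ge2$ and apply (\ref{poh}) with $T=T_i+L$. By (\ref{en}),
\[
F(T_i)\le Ce^{2\kappa L}\big(e^{-\gamma L}+e^{-\gamma'(L_i-L)}\big)^\nu .
\]
Letting $i\to\infty$ and then $L\to\infty$ contradicts $\inf_iF(T_i)>0$. The claim is proved.

\medskip
\noindent{\bf Step 3}: Pointwise lower bounds. By (\ref{rep}) and Jensen's inequality, $\bar f\ge c\,\bar g^{\,p}$, and likewise $\bar g\ge c\bar f^{\,q}$. So Step 2 gives $\bar f,\bar g\ge c$ for $t\ge t_1$. For $|x|=R$, the mean value inequality on $B_{2R}(x)\supset B_R$ gives $u(x)\ge2^{-N}\bar u(R)$, and similarly for $v$. Therefore
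\[
f\ge c\quad\text{and}\quad g\ge c\qquad\text{on }\{t\ge t_1\}.
\]

\medskip
\noindent{\bf Step 4}: Conclusion. Since $p,q\ge1$, Step 3 gives $e^\sigma\le CX$ and $e^{-\sigma}\le CY$ on $\{t\ge t_1\}$. Let $w$ be the function provided by Lemma \ref{key}. By (\ref{low}) there is $s\ge1$ such that $c\Sigma^{-s}\le w\le C\Sigma^s$ on $\{t\ge t_1\}$.

Lemma \ref{rev} with $\delta=1/s$ gives $\int_{K_T}w^2\le C$ for large $T$. Jensen's inequality and (\ref{low}) give $\int_{K_T}w^2\ge c$. Use (\ref{star}) with $\psi(t)=\xi(t/L)$, where $\xi\in C_c^1((1,4))$ equals $1$ on $[2,3]$. We get $cL\le C/L$ for all large $L$, which is absurd. \hfill$\Box$

\section{On stable solutions}

We turn to Theorem \ref{stable}. After Theorem \ref{outside}, two things remain: to exclude stable solutions on the critical hyperbola, and to produce one under (\ref{JL}). For the second we compare with the singular solution, as Chen-Dupaigne-Ghergu \cite{cdg} do for $a=b=0$.

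\medskip
\noindent{\bf Proof of Theorem \ref{stable}:} {\bf Step 1}: There is no stable solution if $\alpha+\beta=n$. Suppose there is one, and assume by symmetry that $\alpha\ge n/2\ge\beta$. Then $p>1$. Put
\[
\tau=\frac{p(q+1)}{p+1},\qquad \varepsilon=\frac{\alpha-n/2}{p(q+1)}\ge0 .
\]
In Lemma \ref{sym} we then have $\tau A=(\tau-1)\alpha+\frac n2$ and $pB=p\beta-\alpha+\frac n2$. Since $\tau\ge1$ and $p\beta>\alpha$, and since $\alpha<n$ and $\beta\le n/2$, each of the numbers $\tau A$, $\tau(n-A)$, $pB$ and $p(n-B)$ is at least $n/2$. Hence
\[
\frac{n^2}{4\lambda(A)}\le\frac{\tau^2}{2\tau-1}\le\tau,\qquad \frac{n^2}{4\lambda(B)}\le\frac{p^2}{2p-1}.
\]
We also have $\frac{(q+1)^2}{4q}\le\frac{q+1}2\le\tau$ and $\frac{(p+1)^2}{4p}\le\frac{p^2}{2p-1}$. Finally, $\tau\frac{p^2}{2p-1}<pq$, since this is equivalent to $p^2<q(p^2+p-1)$.

So (\ref{symcond}) holds, and $w_\varepsilon$ satisfies (\ref{star}) with $t_0=-\infty$. The integrals $\int_{K_T}w_\varepsilon^2$ are bounded for $T\in\R$. For $T\le1$ this holds because $A,B>0$. For $T\ge1$ it follows from $w_\varepsilon\le w_0$ and Lemma \ref{energy}. Take $\psi(t)=\xi(t/L)$, where $\xi\in C_c^1(\R)$ equals $1$ on $[-1,1]$. Then $\int_{|t|<L}w_\varepsilon^2\le C/L$ for all large $L$, a contradiction.

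\medskip
\noindent{\bf Step 2}: A comparison principle. Assume (\ref{JL}). Let $(u_s,v_s)=(a_1|x|^{-\alpha},a_2|x|^{-\beta})$ be the singular solution, where $a_2^p=\lambda(\alpha)a_1$ and $a_1^q=\lambda(\beta)a_2$. Then $pq\,a_1^{q-1}a_2^{p-1}=G^2\le H^2$. So there is $a_3>0$ such that $\zeta_s=|x|^{-\alpha-\kappa}$ and $\eta_s=a_3|x|^{-\beta-\kappa}$ satisfy
\[
-\Delta\zeta_s=H|x|^{-2}\zeta_s\ge p|x|^av_s^{p-1}\eta_s,\qquad -\Delta\eta_s=H|x|^{-2}\eta_s\ge q|x|^bu_s^{q-1}\zeta_s .
\]
Let $(u,v)$ be a positive radial solution, given by Theorem A. It is non-increasing. It tends to zero at infinity, because the bound on $P+Q$ in Lemma \ref{stab} gives a point of every $K_T$ where $f+g\le C$.

Let $(\tilde u,\tilde v)$ be a positive radial solution in $\R^N\setminus\{0\}$ with $\tilde u\le u_s$ and $\tilde v\le v_s$. We claim that if $z_1=\tilde u-u$ and $z_2=\tilde v-v$ are positive near the origin, then they are positive everywhere.

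Let $r_i\in(0,\infty]$ be the first zero of $z_i$. If the claim fails, we may assume by symmetry that $r_1\le r_2$ and $r_1<\infty$. On $(0,r_2)$ the function $z_1$ is strictly superharmonic, so it is negative and decreasing on $(r_1,r_2)$. Since $z_1\to0$ at infinity, $r_2$ is finite. The quotients $z_1/\zeta_s$ and $z_2/\eta_s$ are $O(r^\kappa)$ at the origin and are non-positive at $r_2$. So the larger of their suprema over $(0,r_2)$ is a number $\mu>0$, attained at an interior point. By convexity of the powers, on $(0,r_2)$,
\[
-\Delta z_1\le p|x|^av_s^{p-1}z_2^+\le-\Delta(\mu\zeta_s),\qquad -\Delta z_2\le q|x|^bu_s^{q-1}z_1^+\le-\Delta(\mu\eta_s).
\]
Thus $\mu\zeta_s-z_1$ and $\mu\eta_s-z_2$ are non-negative and superharmonic in $\{0<|x|<r_2\}$. Both are positive near the origin, and one of them has an interior zero. This contradicts the strong maximum principle, and the claim follows.

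\medskip
\noindent{\bf Step 3}: The radial solution is stable. Taking $(\tilde u,\tilde v)=(u_s,v_s)$ in Step 2 gives $u<u_s$ and $v<v_s$. For $R>1$, the rescaled solution $(R^\alpha u(Rx),R^\beta v(Rx))$ therefore also lies below $(u_s,v_s)$, and it exceeds $(u,v)$ near the origin. By Step 2 it exceeds $(u,v)$ everywhere. Differentiating at $R=1$, we find that
\[
\zeta=\alpha u+x\cdot\nabla_xu,\qquad \eta=\beta v+x\cdot\nabla_xv
\]
are non-negative and satisfy (\ref{lin}) with equality in $\R^N\setminus\{0\}$. Since $a,b>-2$, they extend continuously to the origin, with values $\alpha u(0)>0$ and $\beta v(0)>0$. By the strong maximum principle they are positive. Hence $(u,v)$ is stable. \hfill$\Box$

\end{document}
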